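\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ncon}{\nleftrightarrow}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The sharp simplex inequality for percolation and Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the surface tension $\tau$ of the random-cluster model on $\Z^d$, $d\geq3$, with any cluster weight $q\geq1$, above the slab threshold. We prove that $\tau(n_1+\dots+n_d)<\tau(n_1)+\dots+\tau(n_d)$ for linearly independent vectors $n_1,\dots,n_d$. This is the sharp simplex inequality, and it means that the Wulff crystal has no corner. The result covers the whole supercritical phase of Bernoulli percolation, and the Potts models in the range where Cerf and Pisztora established the Wulff construction. The proof attaches to the model a submodular perimeter and takes unions and intersections of translated interfaces. At a corner, these operations would create more almost optimal interfaces than the partition function can account for. As an application, flat interfaces are the only minimizers of the surface energy for their boundary data.
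\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}
\begin{tabular}{lp{0.76\textwidth}}
$|A|$ & cardinality of $A\subseteq\Z^d$, or volume of $A\subseteq\R^d$;\\
$\partial\Lambda$ & sites of $\Z^d\setminus\Lambda$ with a neighbour in $\Lambda$;\\
$\cE(\Lambda)$ & edges with at least one end in $\Lambda$;\\
$\partial_eE$ & edges with exactly one end in $E$;\\
$A\ncon B$ & no open path joins $A$ to $B$;\\
$\ell_n$ & the linear function $x\mapsto n\cdot x$;\\
$H_{n,a}$, $H_n$ & the set $\{x\in\Z^d: n\cdot x>a\}$, and the same set for $a=0$;\\
$R^n_L$ & lattice points of a cube of side $L$, centered at $0$, with a face orthogonal to $n$;\\
$*$-connected & connected by steps of length $1$ in the sup norm;\\
$C,c$ & positive constants depending only on $d,p,q$ and the vectors $n_j$.
\end{tabular}

\section{Introduction}

\subsection{Setting}

Let $d\geq3$, $q\geq1$ and $p\in(0,1)$. For a finite set $\Lambda\subset\Z^d$, the wired random-cluster measure $\phi_\Lambda$ gives to $\omega\in\{0,1\}^{\cE(\Lambda)}$ a probability proportional to
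\[
q^{\#\{\text{clusters of $\omega$ disjoint from }\partial\Lambda\}}\prod_{e\in\cE(\Lambda)}p^{\omega_e}(1-p)^{1-\omega_e}.
\]
We refer to \cite{Gri} for its basic properties. The \emph{surface tension} in the direction of a unit vector $n$ is
\begin{equation}\label{defTau}
\tau(n)\coloneqq\lim_{L\to\infty}-\frac1{L^{d-1}}\log\phi_{R^n_L}\bigl(\partial R^n_L\cap H_n\ncon\partial R^n_L\setminus H_n\bigr).
\end{equation}
The case $q=1$ is Bernoulli percolation. For an integer $q\geq2$, \eqref{defTau} is the free energy per unit area of an interface between two ordered phases of the Potts model. The limit exists, and its positively homogeneous extension to $\R^d$ is even and convex \cite{MMR,Cer,CP00,CP01}. It is thus the support function of the \emph{Wulff crystal}
\[
W\coloneqq\{\xi\in\R^d:\xi\cdot n\leq\tau(n)\text{ for all }n\in\R^d\},
\]
which describes the macroscopic shape of a large finite cluster or of a droplet.

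Convexity is equivalent to the \emph{simplex inequality}: if a non-degenerate simplex has faces of areas $A_0,\dots,A_d$ and unit normals $\nu_0,\dots,\nu_d$, then
\begin{equation}\label{simplex}
A_0\tau(\nu_0)\leq A_1\tau(\nu_1)+\dots+A_d\tau(\nu_d).
\end{equation}
The \emph{sharp} simplex inequality of Dobrushin and Shlosman \cite{DS} asks that \eqref{simplex} be always strict, so that a pyramid cannot be raised on a flat interface at no cost. It was conjectured for these models in dimension $d\geq3$; see the introduction of \cite{CP01}, and \cite[Section~1.2.2]{Coq}. Our purpose is to prove it.

The main tool is a perimeter built from the model. Given $h\geq0$, mark each site of $\Lambda$ with probability $1-e^{-h}$, independently of the other sites and of $\omega$, and write $\Pb^h_\Lambda$ for the joint law. Call a site \emph{active} if it is marked or belongs to $\partial\Lambda$. For $E\subseteq\Z^d$ and $u:\Z^d\to\R$, set
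\begin{align}
\cP^h_\Lambda(E)&\coloneqq-\log\Pb^h_\Lambda\bigl(\{\text{active sites in }E\}\ncon\{\text{active sites not in }E\}\bigr),\label{defP}\\
\cP^h_\Lambda(u)&\coloneqq\int_\R\cP^h_\Lambda(\{u>a\})\dd a.\label{defPu}
\end{align}
The marks pull the interface weakly towards the boundary of $E$. For $h=0$ only $E\cap\partial\Lambda$ matters, and we recover the quantity in \eqref{defTau}. We start from the following consequence of a correlation inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}.

\begin{theorem}\label{submodular}
For every $h\geq0$, every finite $\Lambda$ and all $E,E'\subseteq\Z^d$,
\begin{equation}\label{lattice}
\cP^h_\Lambda(E\cap E')+\cP^h_\Lambda(E\cup E')\leq\cP^h_\Lambda(E)+\cP^h_\Lambda(E').
\end{equation}
The functional \eqref{defPu} is convex, positively homogeneous, and unchanged when a constant is added to $u$.
\end{theorem}

\subsection{Assumption and main result}

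We need one assumption, the usual starting point of coarse graining. Given $k\geq1$, say that $z\in\Z^d$ is \emph{good} if, with diameters taken in the sup norm,
\begin{itemize}
\item the box $kz+[0,k]^d$ contains an open path of diameter $k$, and
\item any two open paths of diameter at least $k$ in $kz+[-3k,3k]^d$ are joined by an open path in that box.
\end{itemize}
Otherwise $z$ is \emph{bad}. We assume:
\begin{enumerate}[\textnormal{(H)}]
\item for every $\eps>0$ there is $k$ such that $0$ is bad with probability at most $\eps$ under the random-cluster measure on $[-6k,6k]^d$, whatever the boundary condition.
\end{enumerate}
By Pisztora's theorem \cite[Theorem~3.1]{Pis}, (H) holds for all $q\geq1$ when $p$ exceeds the slab threshold $\hat p_c(q)<1$. This threshold equals the critical point for $q=1$ \cite{GM} and for $q=2$ \cite{Bod}.

\begin{theorem}\label{main}
Let $d\geq3$ and $q\geq1$, and assume \textnormal{(H)}. If $n_1,\dots,n_d\in\R^d$ are linearly independent, then
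\[
\tau(n_1+\dots+n_d)<\tau(n_1)+\dots+\tau(n_d).
\]
In particular, \eqref{simplex} is strict for every non-degenerate simplex.
\end{theorem}

The theorem applies to Bernoulli percolation for all $p\in(p_c,1)$, and to the Potts models in the whole range treated in \cite{CP01}. Uniqueness of the infinite-volume measure is not required.

\subsection{Remarks and applications}

\subsubsection*{Earlier work.}
In dimension two, interfaces are curves, and Ornstein--Zernike theory gives an analytic and positively curved crystal \cite{CIV}. For $d=3$, Cerf and Kenyon \cite{CK} computed the first correction to $\tau$ as $p\to1$. It describes how the limiting crystal, a cube, gets rounded, but it does not exclude corners at a fixed $p$. Strict convexity is known for large classes of random height functions, by the cluster swapping of Sheffield \cite{She} and the monotonicity method of Lammers and Tassy \cite{LT}. For recent progress on Ising interfaces in $d=3$, see \cite{LL}. A percolation or Potts interface is not a graph, and it interacts with the bulk on both sides. To our knowledge, Theorem~\ref{main} was open for these models even for $p$ close to $1$.

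\subsubsection*{Unions and intersections of translates.}
The idea of the proof comes from Monteil and Pegon \cite{MP}, who study integral functionals under a mass constraint. They get concavity of the minimal energy by replacing a function and one of its translates with their minimum and maximum. For strict concavity, they observe that on an affine piece these operations preserve optimality, and that translations in independent directions then produce too many minimizers. We apply this scheme to \eqref{lattice}. In \cite{MP} the new minimizers contradict compactness; here they contradict a count of entropy. Lattice operations on translates are also basic in the theory of plane-like minimizers \cite{CL}.

\subsubsection*{The cost of confinement.}
Let $\tau_h$ be the surface tension in the presence of marks (Definition~\ref{defTauh}). We show that
\[
\tau_h(n_j)\leq\tau(n_j)+o(h^{1-1/d})\qquad\text{and}\qquad\sum_j\tau_h(n_j)\geq\tau\Bigl(\sum_jn_j\Bigr)+ch^{1-1/d},
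\]
the first bound along a sequence $h\to0$. For the first, we describe a typical interface by few parameters, as in the skeleton method \cite{DKS}, and flatten the resulting shape using its translates. For the second, we assemble translates of $d$ half-spaces into exponentially many staircases, which the marks can tell apart.

\subsubsection*{Corners and edges.}
Geometrically, Theorem~\ref{main} says that $W$ has no corner (see \cite[Section~2.1]{Pfi} and Corollary~\ref{noCorner}). This suffices for the uniqueness of flat interfaces (Corollary~\ref{plateau}). The name ``sharp simplex inequality'' is sometimes used for strict or uniform convexity of $\tau$, which would also exclude edges. We do not prove that stronger property: staircases built from fewer than $d$ directions have zero entropy per unit area.

\subsection{Structure of the paper}
Section~\ref{secPerimeter} contains the proof of Theorem~\ref{submodular} and the flattening argument. The upper and lower bounds on $\tau_h$ (Propositions~\ref{upper} and~\ref{lower}) are proved in Sections~\ref{secUpper} and~\ref{secLower}. In Section~\ref{secMain} we deduce Theorem~\ref{main} and its geometric consequences.

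\section{Disconnection cost and confined surface tension}\label{secPerimeter}

In this section we do not use (H).

\subsection{Submodularity of the disconnection cost}

Step~1 below is the argument of \cite[Section~2]{BHK}. We repeat it because our boundary is wired in the weights but not in the connections.

\begin{proof}[Proof of Theorem~\ref{submodular}]
Attach to each $x\in\Lambda$ a new vertex $x^*$, by an edge which is open when $x$ is marked. Identify the set of terminals $\mathcal T=\partial\Lambda\cup\{x^*:x\in\Lambda\}$ with $\partial\Lambda\cup\Lambda$, and write $\Pb=\Pb^h_\Lambda$. For $S\subseteq\mathcal T$ we then have
\[
\cP^h_\Lambda(S)=-\log\Phi(S),\qquad\Phi(S)\coloneqq\Pb(S\ncon\mathcal T\setminus S)>0.
\]

\medskip\noindent\emph{Step 1: conditional association.}
Let $S,T\subseteq\mathcal T$ be disjoint, let $\mu=\Pb(\,\cdot\mid S\ncon T)$, and let $U$ and $V$ be the sets of vertices connected to $S$ and to $T$. Order the values of $U$ by inclusion and those of $V$ by reverse inclusion. We claim that $(U,V)$ is associated under $\mu$, that is, increasing functions of $(U,V)$ have non-negative covariance.

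The weights factorize across the closed boundary of $U$. Hence, given $U$, the set $V$ is the cluster of $T$ under $\Pb$ conditioned on all edges meeting $U$ being closed. By the FKG lattice condition, this measure is associated and decreases stochastically as $U$ grows. So the law of $V$ given $U$ is associated, and is increasing in $U$ for our orders. The same holds with $U$ and $V$ exchanged.

Start from $U=S$ and resample $V$ and $U$ in turn from these conditional laws. The formula
\[
\operatorname{Cov}(f,g)=\Ex\operatorname{Cov}(f,g\mid U)+\operatorname{Cov}\bigl(\Ex[f\mid U],\Ex[g\mid U]\bigr)
\]
and its analogue for $V$ show that the pair is associated at every step. From every state, one round of resampling leads to $(S,T)$ with positive probability. The chain therefore converges to the law of $(U,V)$ under $\mu$, which proves the claim.

\medskip\noindent\emph{Step 2: conclusion.}
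Let $x\neq y$ be terminals outside $S$, and take $T=\mathcal T\setminus(S\cup\{x,y\})$. Put $Z=\Pb(S\ncon T)$, $\alpha_x=\mu(x\notin V)$ and $\beta_x=\mu(x\notin U)$. By Step~1,
\begin{align*}
\Phi(S\cup\{x\})&\leq Z\mu(x\notin V,\,y\notin U)\leq Z\alpha_x\beta_y,&
\Phi(S\cup\{y\})&\leq Z\alpha_y\beta_x,\\
\Phi(S\cup\{x,y\})&=Z\mu(x,y\notin V)\geq Z\alpha_x\alpha_y,&
\Phi(S)&\geq Z\beta_x\beta_y.
\end{align*}
This is \eqref{lattice} for $S\cup\{x\}$ and $S\cup\{y\}$, and the general case follows by telescoping. Finally, $\cP^h_\Lambda$ vanishes on $\emptyset$ and on $\mathcal T$, so \eqref{defPu} is its Choquet--Lov\'asz extension. The extension of a submodular function is convex \cite{Lov}, and the other two properties follow from \eqref{defPu}.
\end{proof}

We shall use Theorem~\ref{submodular} in the form $\cP^h_\Lambda(\sum_iu_i)\leq\sum_i\cP^h_\Lambda(u_i)$. When the $u_i$ are indicator functions, the level sets of their sum are the sets obtained by repeatedly replacing two sets with their intersection and union.

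\subsection{Gluing}

Set $J\coloneqq-\log(1-p)$.

\begin{lemma}\label{gluing}
Let $\Lambda_i\subseteq\Lambda$ be sets whose edge sets $\cE(\Lambda_i)$ are pairwise disjoint. Then
\begin{equation}\label{glue}
\cP^h_\Lambda(E)\leq\sum_i\cP^h_{\Lambda_i}(E)+J\,\Bigl|\bigl(\partial_eE\cap\cE(\Lambda)\bigr)\setminus\bigcup_i\cE(\Lambda_i)\Bigr|.
\end{equation}
Moreover, changing $E$ at $m$ sites changes $\cP^h_\Lambda(E)$ by at most $2dJm$.
\end{lemma}

\begin{proof}
Consider an open path between two active sites, exactly one of which is in $E$. Cut it at each vertex outside $\bigcup_i\Lambda_i$. One of the pieces has exactly one end in $E$. This piece is either an edge counted in \eqref{glue}, or a path in some $\cE(\Lambda_i)$ whose ends are active for $\Lambda_i$. So the event in \eqref{defP} occurs if it occurs in each $\Lambda_i$ and the counted edges are closed.

These events are decreasing. Given all other edges, the configuration in $\cE(\Lambda_i)$ is dominated by $\phi_{\Lambda_i}$, and a single edge is closed with probability at least $1-p$. This proves \eqref{glue}. For the last statement, close all edges at the $m$ sites and use the FKG inequality.
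\end{proof}

\subsection{Flattening an interface by its translates}

\begin{definition}\label{defTauh}
For $h\geq0$ and $n\in\R^d$, the confined surface tension $\tau_h(n)$ is the infimum of the numbers $\gamma$ for which there is $C_\gamma<\infty$ such that
\[
\cP^h_\Lambda(\ell_n)\leq\gamma|\Lambda|+C_\gamma|\partial\Lambda|\quad\text{for every finite }\Lambda\subset\Z^d.
\]
\end{definition}

The function $\tau_h$ is positively homogeneous. Although it is defined through half-spaces, it can be bounded using any other shape.

\begin{proposition}\label{flatten}
Let $|n|=1$, let $L$ be large, $R=R^n_L$ and $|a|\leq L/2-\sqrt L$. If $E$ coincides with $H_{n,a}$ outside $R$, then for every $h\geq0$,
\begin{equation}\label{flat}
\tau(n)\leq\frac{\cP^0_R(E)}{L^{d-1}}+\frac CL\qquad\text{and}\qquad\tau_h(n)\leq\frac{\cP^h_R(E)}{L^{d-1}}+\frac CL.
\end{equation}
\end{proposition}

\begin{proof}
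\emph{Step 1: tiling a hyperplane.}
In the hyperplane $\{n\cdot x=-a\}$, take a square grid of mesh $L+10\sqrt d$ parallel to the sides of the cube. Choose a lattice point $z_i$ within distance $\sqrt d$ of each grid point. The tiles $R_i=R+z_i$ are such that the sets $R_i\cup\partial R_i$ are disjoint. Let $E^\infty$ coincide with $E+z_i$ on $R_i\cup\partial R_i$, and with $H_n$ elsewhere.

An edge of $\partial_eE^\infty$ which is in no $\cE(R_i)$ lies within distance $C$ of $n^\perp$ and of a lateral face of a tile. There are at most $CL^{d-2}$ such edges per tile. Let $\gamma=L^{1-d}\cP^h_R(E)+C/L$. Applying \eqref{glue} to the tiles contained in a finite set $\Lambda$, we get
\begin{equation}\label{tiles}
\cP^h_\Lambda(E^\infty)\leq\gamma L^{d-1}\,\#\{i:z_i\in\Lambda\}+C_L\,\#\{i:\dist(z_i,\partial\Lambda)\leq CL\},
\end{equation}
where $C_L$ does not depend on $\Lambda$.

Take $h=0$ and $\Lambda=R^n_K$, with $K\to\infty$. The first count in \eqref{tiles} is at most $(K/L)^{d-1}+O(K^{d-2})$, and the second is $O(K^{d-2})$. The sets $E^\infty$ and $H_n$ differ at $O(K^{d-2})$ sites of $\partial R^n_K$. The first inequality in \eqref{flat} now follows from Lemma~\ref{gluing}.

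\medskip\noindent\emph{Step 2: summing the translates.}
Let
\[
u_K\coloneqq K^{1-d}\sum_{z\in R^n_K}\mathbf 1_{E^\infty-z}.
\]
Fix $x\in\Z^d$ and a basis vector $e_j$. The sum defining $u_K(x+e_j)-u_K(x)$ telescopes along each lattice line of direction $e_j$, leaving only its two end terms. Replacing $E^\infty$ with $H_n$ changes $O(K^{d-2})$ of these terms. For $H_n$, the sum is the signed number of lines crossing $n^\perp$ inside the cube, namely $(n\cdot e_j)K^{d-1}+O(K^{d-2})$. Hence $u_K-u_K(0)\to\ell_n$ pointwise.

For fixed $\Lambda$, the functional $\cP^h_\Lambda$ is a continuous function of finitely many values. By Theorem~\ref{submodular} and translation invariance,
\[
\cP^h_\Lambda(\ell_n)=\lim_{K\to\infty}\cP^h_\Lambda(u_K)\leq\liminf_{K\to\infty}K^{1-d}\sum_{z\in R^n_K}\cP^h_{\Lambda+z}(E^\infty).
\]
Insert \eqref{tiles}. For each fixed $x$, at most $(K/L)^{d-1}+O(K^{d-2})$ points $z\in R^n_K$ satisfy $x+z\in\{z_i\}$. The right hand side is thus at most $\gamma|\Lambda|+C'_L|\partial\Lambda|$.
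\end{proof}

\section{Upper bound for the confined surface tension}\label{secUpper}

By Proposition~\ref{flatten}, it is enough to find one shape of low cost. We associate with a typical interface a set of bounded perimeter, and approximate this set within a small deterministic family. One member of the family must then be likely.

\subsection{The set occupied by the upper phase}

The next lemma is a standard coarse graining, in the spirit of \cite{Pis,Cer}. We use the following fact (see \cite[Lemma~2.1]{DP} and \cite{Tim}): if a finite set $U\subset\Z^d$ and its complement are both connected, then the sites of $U$ adjacent to the complement form a $*$-connected set.

\begin{lemma}\label{phase}
Assume \textnormal{(H)}. Let $|n|=1$, $R=R^n_L$ and $D=\{\partial R\cap H_n\ncon\partial R\setminus H_n\}$. There is a constant $C_0$ such that, for $L$ large, with probability at least $1/2$ under $\phi_R(\,\cdot\mid D)$, there exist $F\subseteq R$ and a connected set $Y\supseteq\partial R$ satisfying:
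\begin{enumerate}[\textnormal{(i)}]
\item $|Y|\leq C_0L^{d-1}$, and each edge of $\partial_eF$ has an end in $Y$;
\item $(F\setminus Y)\cup(\partial R\cap H_n)\ncon\bigl(R\setminus(F\cup Y)\bigr)\cup(\partial R\setminus H_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $k$ from (H), with $\eps$ small depending only on $d$. Identify $z\in\Z^d$ with the cell $kz+[0,k)^d$. Call it \emph{inner} if all sites of $kz+[-6k,6k]^d$ are in $R$. These boxes are disjoint for cells which are congruent modulo $13$. So $m$ given inner cells are all bad with probability at most $\eps^{m/13^d}$.

\medskip\noindent\emph{Step 1: construction of $Y$.}
Let $\mathbf B$ be the infinite connected component of the set of cells which are bad or not inner. By convexity of the cube, it contains all cells which are not inner. Let $\mathbf B_0$ be the set of its inner cells. Let $Y$ consist of the sites within sup distance $20k$ of $\partial R$ or of a cell of $\mathbf B_0$. This set is connected.

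Together with the $O(L^{d-1})$ cells near $\partial R$, the cells of $\mathbf B_0$ form a connected set. So $\mathbf B_0$ has at most $C_d^me^{CL^{d-1}}$ possible values of cardinality $m$, where $C_d$ depends only on $d$. For $\eps$ small, this gives
\[
\phi_R(|\mathbf B_0|\geq tL^{d-1})\leq e^{(C-t)L^{d-1}}\quad\text{for all }t>0.
\]
Since $\phi_R(D)\geq e^{-CL^{d-1}}$, the bound on $|Y|$ holds with conditional probability at least $1/2$ if $C_0$ is large.

\medskip\noindent\emph{Step 2: construction of $F$.}
Let $U$ be a connected component of the complement of $\mathbf B$. Call \emph{rim} of $U$ the set of its cells adjacent to $\mathbf B$. The rim consists of good cells, and it is $*$-connected because the complement of $U$ is connected. By the definition of a good cell, all open paths of diameter at least $k$ in the boxes $kz+[-3k,3k]^d$, for $z$ in the rim, belong to a single cluster $\mathcal C_U$.

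Let $F$ be the union of the cells of those $U$ for which $\mathcal C_U$ meets $\partial R\cap H_n$. Each edge of $\partial_eF$ has an end in a rim, and $Y$ contains all sites within distance $k$ of a rim. This proves (i).

A site $x\in R\setminus Y$ lies in a cell of some $U$. An open path from $x$ which leaves $U$ meets the rim at distance more than $k$ from $x$, and so $x\in\mathcal C_U$. Thus a path violating (ii) would either show that a cluster $\mathcal C_U$ with $U$ outside $F$ meets $\partial R\cap H_n$, or join the two parts of $\partial R$. Both are impossible on $D$.
\end{proof}

\subsection{Approximation by pieces of half-spaces}

A set of bounded perimeter is nearly flat at most places and scales. The following version combines De Giorgi's excess with a summation over scales as in \cite{Dor}. The gap between successive scales is chosen to absorb a logarithm later on.

\begin{lemma}\label{approx}
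Let $r_i=i!$ for $i\geq3$. For all integers $N\geq r_i^{d-1}$ there is a family $\cG_{i,N}$ of subsets of $\Z^d$, with
\begin{equation}\label{entropy}
\log|\cG_{i,N}|\leq CNr_i^{1-d}\log r_i,
\end{equation}
and the following property. Let $F\subset\Z^d$ be finite, and suppose that each edge of $\partial_eF$ has an end in a connected set $Y\subseteq[-N,N]^d$ with $|Y|\leq N$. Then there are numbers $a_i\geq0$ with $\sum_ia_i\leq2d$ such that, whenever $r_i^{d-1}\leq N$,
\begin{equation}\label{error}
\min_{G\in\cG_{i,N}}|F\triangle G|\leq CNr_i\bigl(\sqrt{a_i}+1/i\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Identify $F$ with $F+[0,1)^d\subset\R^d$, which has perimeter at most $2dN$. Let $u_1=\mathbf 1_F$, and for $i\geq2$ let $u_i(x)$ be the average of $u_{i-1}$ on the ball of center $x$ and radius $2d\,i!$. Averaging decreases the total variation, so
\[
a_i\coloneqq N^{-1}\bigl(\|\nabla u_{i-1}\|_1-\|\nabla u_i\|_1\bigr)\geq0\qquad\text{and}\qquad\sum_{i\geq3}a_i\leq2d.
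\]
Fix $i\geq3$, and write $r=r_i$ and $u=u_{i-1}$. Then $u$ is Lipschitz, and
\[
\|u-\mathbf 1_F\|_1\leq CN\sum_{j<i}j!\leq CNr/i.
\]
For $x\in\R^d$, let $B_x$ be the ball of center $x$ and radius $2dr$, and set
\[
m(x)=\int_{B_x}|\nabla u|,\quad b(x)=m(x)-\Bigl|\int_{B_x}\nabla u\Bigr|,\quad\delta(x)=r\sqrt{m(x)b(x)}+\int_{B_x}|u-\mathbf 1_F|.
\]
By Fubini's theorem, $\int m\leq Cr^dN$ and $\int b=|B_0|Na_i$. The Cauchy--Schwarz inequality and an average over $x_0$ give a grid $\Gamma=x_0+r\Z^d$ with
\begin{equation}\label{sumDelta}
\sum_{x\in\Gamma}\delta(x)\leq CNr\bigl(\sqrt{a_i}+1/i\bigr).
\end{equation}
Let $Q_x$ and $Q'_x$ be the half-open cubes of center $x$ and of sides $r$ and $3r$.

\medskip\noindent\emph{Step 1: there is a half-space $K_x$ with $|(F\triangle K_x)\cap Q'_x|\leq C\delta(x)$.}
Choose a unit vector $\nu$ such that $\int_{B_x}(|\nabla u|-\partial_\nu u)=b(x)$. Write $\nabla'u$ for the part of $\nabla u$ orthogonal to $\nu$. Since $|\nabla'u|^2\leq2|\nabla u|(|\nabla u|-\partial_\nu u)$, we have
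\[
\int_{B_x}|\nabla'u|\leq\sqrt{2m(x)b(x)},\qquad\int_{B_x}(\partial_\nu u)_-\leq b(x)\leq\sqrt{m(x)b(x)}.
\]
Take a cube $Q$ of side $3\sqrt d\,r$ with a face orthogonal to $\nu$, such that $Q'_x\subseteq Q\subseteq B_x$. Let $g(t)$ be the average of $u$ on the slice $Q\cap\{\nu\cdot y=t\}$, and let $\bar g(t)=\sup_{s\leq t}g(s)$. Then $0\leq\bar g-g\leq Cr^{1-d}b(x)$. With the Poincar\'e inequality on each slice, this gives
\[
\int_Q|\mathbf 1_F(y)-\bar g(\nu\cdot y)|\dd y\leq C\delta(x).
\]
As $\bar g$ is non-decreasing, $\{y\in Q:\bar g(\nu\cdot y)>1/2\}$ is the trace on $Q$ of a half-space $K_x$. The integrand above is at least $1/2$ on $F\triangle K_x$, which proves the claim.

Put $\tilde G=\bigcup_{x\in\Gamma}(K_x\cap Q_x)$. By averaging, there is $y\in[0,1)^d$ such that $G=\{z\in\Z^d:z+y\in\tilde G\}$ satisfies $|F\triangle G|\leq|F\triangle\tilde G|$. By \eqref{sumDelta}, this is bounded as in \eqref{error}. Let $\cG_{i,N}$ be the family of all sets $G$ obtained in this way. It remains to count them.

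\medskip\noindent\emph{Step 2: few cubes need to be described.}
Fix a small $\kappa=\kappa(d)>0$. Call $x\in\Gamma$ \emph{quiet} if $\delta(x)\leq\kappa r^d$ and $F$ has perimeter at most $\kappa r^{d-1}$ in $Q'_x$. By \eqref{sumDelta}, at most $CNr^{1-d}$ points are not quiet, and they all lie within distance $Cr$ of $Y$.

If $x$ is quiet, the Poincar\'e inequality and Step~1 show that $K_x$ fills a fraction at most $C\kappa$, or at least $1-C\kappa$, of $Q'_x$. A half-space which meets $Q_x$ fills a fixed fraction of $Q'_x$. Hence $K_x\cap Q_x$ is empty in the first case and equal to $Q_x$ in the second. Two quiet neighbours are in the same case, since their larger cubes overlap.

Record the points which are not quiet and all their neighbours. The set $G$ is determined by the recorded cubes and by its traces on them. Indeed, any other cube is joined to a recorded cube by a chain of quiet ones; and if nothing is recorded, then $G=\emptyset$.

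\medskip\noindent\emph{Step 3: counting.}
There are at most $l=\lceil CNr^{1-d}\rceil$ recorded cubes. A walk of length at most $2N$ visits all of $Y$. List the cubes in an order in which this walk passes within distance $Cr$ of them, repeating the last one so as to have $l$ terms. The first corner and the successive differences of corners of the corresponding discrete cubes form a vector of $\Z^{dl}$, with $\ell^1$ norm at most $CN+Crl\leq CN$. The number of such vectors is at most $(C(1+N/l))^{dl}\leq r^{Cl}$.

Half-spaces have VC dimension $d+1$, so they leave at most $(r^d+1)^{d+1}$ traces on $r^d$ points. There are thus at most $r^{Cl}$ choices for the traces, and \eqref{entropy} follows.
\end{proof}

\subsection{The cost of confinement}

\begin{proposition}\label{upper}
Assume \textnormal{(H)}, and let $n_1,\dots,n_d$ be non-zero vectors. For every $\eps\in(0,1)$ there is $h\in(0,\eps]$ such that
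\[
\tau_h(n_j)\leq\tau(n_j)+C\eps^{1/d}h^{1-1/d}\qquad\text{for }j=1,\dots,d.
\]
\end{proposition}

\begin{proof}
By homogeneity we may assume $|n_j|=1$. Let $N=\lceil C_0L^{d-1}\rceil$. In each cube $R^{n_j}_L$, condition on $D$ and on the conclusion of Lemma~\ref{phase}. Call the resulting law $\mu_j$. Under $\mu_j$, Lemma~\ref{approx} applies to $(F,Y)$ and gives random numbers $a_i$.

\medskip\noindent\emph{Step 1: choice of a scale.}
Take $i_0\geq3$ with $\log i_0\leq\eps i_0$. Since $\sum_i1/(i\log i)$ diverges, we can take $i_1$ with
\[
\sum_{i=i_0}^{i_1}\frac\eps{i\log i}>2d^2\geq\sum_i\sum_j\Ex_{\mu_j}[a_i].
\]
So some $i\in[i_0,i_1]$ satisfies $\Ex_{\mu_j}[a_i]\leq\eps/(i\log i)$ for all $j$. We let $L\to\infty$ along a sequence for which $i$ is constant. Set
\[
r=r_i,\qquad\lambda=i\log i\geq\log r,\qquad w=r\sqrt{\eps/\lambda}.
\]
The choice of $i_0$ gives $w\geq r/i\geq1$. By Markov's inequality and \eqref{error}, with $\mu_j$-probability at least $1/2$ there is $G\in\cG_{i,N}$ such that
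\begin{equation}\label{mismatch}
|Y\cup(F\triangle G)|\leq CwL^{d-1}.
\end{equation}

\medskip\noindent\emph{Step 2: choice of a shape.}
Fix $j$ and write $R=R^{n_j}_L$. By Step~1, there is a deterministic $G$ for which the conclusion of Lemma~\ref{phase} and \eqref{mismatch} hold with $\phi_R$-probability at least $\phi_R(D)/(4|\cG_{i,N}|)$. Let $E=(G\cap R)\cup(H_{n_j}\setminus R)$.

Given such a configuration, no site of $Y\cup(F\triangle G)$ is marked with probability at least $e^{-ChwL^{d-1}}$. In that case, the event in \eqref{defP} occurs for $E$, by Lemma~\ref{phase}(ii). Using \eqref{entropy}, we obtain
\[
\cP^h_R(E)\leq-\log\phi_R(D)+\log4+C\bigl(\lambda r^{1-d}+hw\bigr)L^{d-1}.
\]
Proposition~\ref{flatten} and the limit $L\to\infty$ give $\tau_h(n_j)\leq\tau(n_j)+C(\lambda r^{1-d}+hw)$.

\medskip\noindent\emph{Step 3: choice of $h$.}
Define $h$ by $hw=\lambda r^{1-d}$. Since $d\geq3$ and $\eps\leq\lambda$,
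\[
hw^d=\lambda(\eps/\lambda)^{(d-1)/2}\leq\eps.
\]
Hence $h\leq\eps$, and $hw=(hw^d)^{1/d}h^{1-1/d}\leq\eps^{1/d}h^{1-1/d}$.
\end{proof}

\section{Lower bound by random staircases}\label{secLower}

We first show that random staircases cost on average no more than the half-spaces they are made of. We then show that a given configuration is compatible with only an exponentially small fraction of them.

\subsection{Staircases with independent steps}

The level sets of a sum of $m$ integer-valued functions are regular staircases. The next lemma says that their steps can be perturbed independently at no cost. It uses one sorting operation per function, with new randomness after each.

\begin{lemma}\label{stairs}
Let $g_1,\dots,g_m:\Z^d\to\Z$, and let $(\eta_\alpha)_{\alpha\in\Z^m}$ be independent and uniform in $(0,1)$. The random function
\[
v_m(x)\coloneqq g_1(x)+\dots+g_m(x)+\eta_{(g_1(x),\dots,g_m(x))}
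\]
satisfies $\Ex\,\cP^h_\Lambda(v_m)\leq\sum_{j=1}^m\cP^h_\Lambda(g_j)$.
\end{lemma}

\begin{proof}
We argue by induction, $v_0$ being constant. Let $\sigma=g_1+\dots+g_m$. For $l\in\Z$ and $t\in[0,1)$,
\begin{align*}
\{v_m>l+t\}&=\{\sigma>l\}\cup\{\sigma=l,\ \eta_{(g_1,\dots,g_m)}>t\},\\
\{v_{m-1}+g_m>l+t\}&=\{\sigma>l\}\cup\{\sigma=l,\ \eta_{(g_1,\dots,g_{m-1})}>t\}.
\end{align*}
On $\{\sigma=l\}$, the value of $g_m$ is determined by $g_1,\dots,g_{m-1}$. So the two random sets have the same law. Integrating over the level and using Theorem~\ref{submodular},
\[
\Ex\,\cP^h_\Lambda(v_m)=\Ex\,\cP^h_\Lambda(v_{m-1}+g_m)\leq\Ex\,\cP^h_\Lambda(v_{m-1})+\cP^h_\Lambda(g_m).\qedhere
\]
\end{proof}

\subsection{Clusters which straddle a hyperplane}

We use two classical results. A site percolation in which each site is open with probability close to $1$, conditionally on all sites beyond a fixed distance, dominates a Bernoulli percolation of density close to $1$ \cite{LSS}. For the latter, a cube of large side $l$ contains a cluster with at least $3/4$ of its sites, except with probability $e^{-cl^{d-1}}$ \cite[Theorem~1.1]{DP}.

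\begin{lemma}\label{pure}
Assume \textnormal{(H)} and let $|\nu|=1$. There is $c_0>0$ such that, for every large integer $s$ and every boundary condition on $x+[-s,s]^d$, the following holds with probability at least $1-e^{-c_0s^{d-1}}$: some open cluster of this box has at least $c_0s^d$ sites in each of the two sets $\{y:\pm\nu\cdot(y-x)>d\}$.
\end{lemma}

When this event occurs, we say that $x$ is \emph{pure}.

\begin{proof}
Take $k$ from (H), with $\eps$ small. The points $z$ with $kz+[-6k,6k]^d\subseteq x+[-s,s]^d$ contain a cube of side $2s/k-C$. By the results just recalled, except with probability $e^{-cs^{d-1}}$, a connected set of good points fills $3/4$ of this cube. The paths of diameter $k$ in the corresponding boxes $kz+[0,k]^d$ belong to one open cluster of $x+[-s,s]^d$. By central symmetry, each of the two sets in the statement contains a fraction $1/2-o(1)$ of all the boxes. So the cluster meets at least $c(s/k)^d$ boxes in each set.
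\end{proof}

\subsection{The entropy gain}

\begin{proposition}\label{lower}
Assume \textnormal{(H)}, and let $n_1,\dots,n_d$ be linearly independent. There is $c>0$ such that, for all small $h>0$,
\[
\tau_h(n_1)+\dots+\tau_h(n_d)\geq\tau(n_1+\dots+n_d)+ch^{1-1/d}.
\]
\end{proposition}

\begin{proof}
By homogeneity we may assume that $n=\sum_jn_j$ is a unit vector. Apply Lemma~\ref{pure} with $\nu=n_d/|n_d|$. Fix $A$ with $2e^{-c_0A^d}\leq1/3$, and set
\[
s=\lceil Ah^{-1/d}\rceil,\qquad M=Bs,
\]
where the large constant $B$, independent of $h$, is chosen in Step~3. We then fix $h$ small and let $L\to\infty$, with $R=R^n_L$. The symbols $o$ and $O$ refer to this limit.

\medskip\noindent\emph{Step 1: a random staircase of low cost.}
For $j<d$, let $g_j(x)=\lfloor n_j\cdot x/M+\theta_j\rfloor$. The average of $\cP^h_R(g_j)$ over $\theta_j\in[0,1)$ is $\cP^h_R(\ell_{n_j})/M$, and we fix $\theta_j$ so as not to exceed it. Let $v_{d-1}$ be as in Lemma~\ref{stairs}, and put $v=Mv_{d-1}+\ell_{n_d}$. Then $|v-\ell_n|\leq dM$, and
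\[
\int_\R\Ex\,\cP^h_R(\{v>a\})\dd a\leq\sum_{j=1}^d\cP^h_R(\ell_{n_j})\leq\Bigl(\sum_{j=1}^d\tau_h(n_j)+o(1)\Bigr)L^d.
\]
Choose a level $a$ with $|a|\leq L/2-\sqrt L$ at which the integrand is at most its mean over this range. Let $S$ coincide with $\{v>a\}$ in $R$, and with $H_{n,a}$ outside $R$. The sets $\{v>a\}$ and $H_{n,a}$ agree outside the slab
\[
\Sigma\coloneqq\{x\in\R^d:|n\cdot x-a|\leq dM\},
\]
which contains $O(L^{d-2})$ sites of $\partial R$. By Lemma~\ref{gluing},
\begin{equation}\label{cheap}
\Ex\,\cP^h_R(S)\leq\Bigl(\sum_{j=1}^d\tau_h(n_j)+o(1)\Bigr)L^{d-1}.
\end{equation}

Let us describe $S$. For $\alpha\in\Z^{d-1}$, put $t_\alpha(x)=(a-n_d\cdot x)/M-\sum_j\alpha_j$ and
\[
Q_\alpha\coloneqq\{x\in\R^d:g_j(x)=\alpha_j\text{ for }j<d,\ 0\leq t_\alpha(x)<1\}.
\]
As the $n_j$ are independent, each $Q_\alpha$ is a translate of a fixed parallelepiped dilated by $M$. These sets are disjoint, lie in $\Sigma$, and are translates of one another along a lattice of $n^\perp$. The number $N$ of those contained in the cube defining $R$ is therefore at least $c(L/M)^{d-1}$. In each of them, $S$ is the half-space $\{t_\alpha<\eta_\alpha\}$.

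\medskip\noindent\emph{Step 2: few sites are not pure.}
Consider the sites $x\in\Sigma$ whose box $x+[-s,s]^d$ lies in the cube, and split them into classes modulo $2s+1$. A class has at most $CB(L/s)^{d-1}$ elements. For $h$ small, it thus has at most $e^{L^{d-1}}$ subsets. The boxes of a class are disjoint, so $m$ given elements all fail to be pure with probability at most $e^{-c_0ms^{d-1}}$.

Take $m=\lceil c_0^{-1}(\tau(n)+3)(L/s)^{d-1}\rceil$, and sum over the subsets and the classes. We obtain an event $\Omega$ with
\[
\phi_R(\Omega^c)\leq e^{-(\tau(n)+1)L^{d-1}},
\]
on which at most $(2s+1)^dm\leq CsL^{d-1}$ of the sites considered are not pure. The last constant does not depend on $B$.

\medskip\noindent\emph{Step 3: a configuration excludes most staircases.}
Fix $\omega\in\Omega$. At least $N/2$ of the $N$ parallelepipeds contain at most $CsM^{d-1}$ of the sites just counted. Let $Q_\alpha$ be one of them. Consider the unit cubes centered at the pure sites $x$ with $x+[-s,s]^d\subseteq Q_\alpha$. They cover all of $Q_\alpha$ except for a volume $CsM^{d-1}=CM^d/B$. We choose $B$ so that this is at most $|Q_\alpha|/4$.

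By Fubini's theorem, with probability at least $3/4$ the hyperplane $\{t_\alpha=\eta_\alpha\}$ meets one of these unit cubes. In that case an open cluster has $c_0s^d$ sites in $Q_\alpha\cap S$, and as many in $Q_\alpha\setminus S$. Both groups contain a mark with probability at least $1-2e^{-c_0hs^d}\geq2/3$.

So with probability at least $1/2$ over $\eta_\alpha$ and the marks in $Q_\alpha$, an open path joins a marked site of $Q_\alpha\cap S$ to a marked site of $Q_\alpha\setminus S$. Given $\omega$, these events are independent for different $\alpha$. The event in \eqref{defP} for the set $S$ thus has conditional probability at most $2^{-N/2}$.

\medskip\noindent\emph{Step 4: conclusion.}
That event is contained in $D=\{\partial R\cap H_{n,a}\ncon\partial R\setminus H_{n,a}\}$. By Proposition~\ref{flatten}, $\phi_R(D)\leq e^{-(\tau(n)-o(1))L^{d-1}}$. Jensen's inequality gives
\[
e^{-\Ex\,\cP^h_R(S)}\leq\Ex\,e^{-\cP^h_R(S)}\leq2^{-N/2}\phi_R(D)+\phi_R(\Omega^c)\leq e^{-(\tau(n)+cM^{1-d}-o(1))L^{d-1}}.
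\]
We compare with \eqref{cheap} and use $M\leq Ch^{-1/d}$.
\end{proof}

\section{The sharp simplex inequality and applications}\label{secMain}

Throughout this section we assume (H).

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eps$ be small, and let $h\in(0,\eps]$ be given by Proposition~\ref{upper}. By Proposition~\ref{lower},
\[
\sum_j\tau(n_j)\geq\sum_j\tau_h(n_j)-C\eps^{1/d}h^{1-1/d}\geq\tau\Bigl(\sum_jn_j\Bigr)+\bigl(c-C\eps^{1/d}\bigr)h^{1-1/d}.
\]
The constants do not depend on $\eps$ or $h$, so the last term is positive for $\eps$ small.

For a non-degenerate simplex with outer normals $\nu_j$, the vectors $n_j=A_j\nu_j$, $1\leq j\leq d$, are independent and their sum is $-A_0\nu_0$. Since $\tau$ is even, \eqref{simplex} is strict.
\end{proof}

\subsection{Absence of corners}

A \emph{corner} of a convex body is a boundary point at which the outer normals of the supporting hyperplanes span $\R^d$.

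\begin{corollary}\label{noCorner}
The Wulff crystal $W$ has no corner. In particular, it is not a polytope.
\end{corollary}

\begin{proof}
The outer normals at $\xi\in\partial W$ are the vectors $\nu$ with $\xi\cdot\nu=\tau(\nu)$. If $d$ of them, $n_1,\dots,n_d$, were independent, we would get $\sum_j\tau(n_j)=\xi\cdot\sum_jn_j\leq\tau(\sum_jn_j)$, contrary to Theorem~\ref{main}.
\end{proof}

\subsection{Uniqueness of flat interfaces}

The large deviation principles of \cite{Cer,CP00,CP01} reduce the description of macroscopic interfaces to the minimization of the surface energy. Convexity of $\tau$ shows that a hyperplane is a minimizer for its own boundary data. We can now show that it is the only one, in every direction.

\begin{corollary}\label{plateau}
Let $|n|=1$, let $H=\{x\in\R^d:n\cdot x>0\}$, and let $O$ be an open ball. If $A\subset\R^d$ has locally finite perimeter, $A\triangle H\Subset O$ and $|A\triangle H|>0$, then
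\[
\int_{\partial^*A\cap O}\tau(\nu_A)\dd\mathcal H^{d-1}>\tau(n)\,\mathcal H^{d-1}(\partial H\cap O),
\]
where $\nu_A$ is the inner normal on the reduced boundary $\partial^*A$.
\end{corollary}

\begin{proof}
Take $\xi\in\partial W$ with $\xi\cdot n=\tau(n)$. Since $\mathbf 1_A-\mathbf 1_H$ has compact support in $O$, its gradient has zero integral. Therefore
\[
\int_{\partial^*A\cap O}\tau(\nu_A)\dd\mathcal H^{d-1}\geq\int_{\partial^*A\cap O}\xi\cdot\nu_A\dd\mathcal H^{d-1}=\tau(n)\,\mathcal H^{d-1}(\partial H\cap O).
\]
If equality holds, then $n$ and almost every value of $\nu_A$ are outer normals of $W$ at $\xi$. By Corollary~\ref{noCorner}, they are all orthogonal to some $v\neq0$. Then $\partial_v(\mathbf 1_A-\mathbf 1_H)=0$ in the sense of distributions. A compactly supported function with this property vanishes almost everywhere, which contradicts $|A\triangle H|>0$.
\end{proof}

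\begin{thebibliography}{MMR92}

\bibitem[BHK06]{BHK} J.~van den Berg, O.~H\"aggstr\"om and J.~Kahn, \emph{Some conditional correlation inequalities for percolation and related processes}, Random Structures Algorithms 29 (2006).

\bibitem[Bod05]{Bod} T.~Bodineau, \emph{Slab percolation for the Ising model}, Probab. Theory Related Fields 132 (2005).

\bibitem[CL01]{CL} L.~Caffarelli and R.~de la Llave, \emph{Planelike minimizers in periodic media}, Comm. Pure Appl. Math. 54 (2001).

\bibitem[CIV08]{CIV} M.~Campanino, D.~Ioffe and Y.~Velenik, \emph{Fluctuation theory of connectivities for subcritical random cluster models}, Ann. Probab. 36 (2008).

\bibitem[Cer00]{Cer} R.~Cerf, \emph{Large deviations for three dimensional supercritical percolation}, Ast\'erisque 267 (2000).

\bibitem[CK01]{CK} R.~Cerf and R.~Kenyon, \emph{The low-temperature expansion of the Wulff crystal in the 3D Ising model}, Comm. Math. Phys. 222 (2001).

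\bibitem[CP00]{CP00} R.~Cerf and \'A.~Pisztora, \emph{On the Wulff crystal in the Ising model}, Ann. Probab. 28 (2000), 947--1017.

\bibitem[CP01]{CP01} R.~Cerf and \'A.~Pisztora, \emph{Phase coexistence in Ising, Potts and percolation models}, Ann. Inst. H.~Poincar\'e Probab. Statist. 37 (2001), 643--724.

\bibitem[Coq14]{Coq} L.~Coquille, \emph{Examples of DLR states which are not weak limits of finite volume Gibbs measures with deterministic boundary conditions}, arXiv:1411.3265.

\bibitem[DP96]{DP} J.-D.~Deuschel and \'A.~Pisztora, \emph{Surface order large deviations for high-density percolation}, Probab. Theory Related Fields 104 (1996).

\bibitem[DKS92]{DKS} R.~Dobrushin, R.~Koteck\'y and S.~Shlosman, \emph{Wulff construction: a global shape from local interaction}, Amer. Math. Soc., 1992.

\bibitem[DS92]{DS} R.~Dobrushin and S.~Shlosman, \emph{Thermodynamic inequalities for the surface tension and the geometry of the Wulff construction}, in Ideas and methods in quantum and statistical physics, Cambridge Univ. Press, 1992.

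\bibitem[Dor85]{Dor} J.~R.~Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985).

\bibitem[Gri06]{Gri} G.~Grimmett, \emph{The random-cluster model}, Springer, 2006.

\bibitem[GM90]{GM} G.~Grimmett and J.~Marstrand, \emph{The supercritical phase of percolation is well behaved}, Proc. Roy. Soc. London Ser. A 430 (1990).

\bibitem[LT24]{LT} P.~Lammers and M.~Tassy, \emph{Macroscopic behavior of Lipschitz random surfaces}, Probab. Math. Phys. 5 (2024).

\bibitem[LL26]{LL} B.~Laslier and E.~Lubetzky, \emph{GFF for 3D Ising interfaces in three moves of Tetris}, arXiv:2611.16943.

\bibitem[LSS97]{LSS} T.~Liggett, R.~Schonmann and A.~Stacey, \emph{Domination by product measures}, Ann. Probab. 25 (1997).

\bibitem[Lov83]{Lov} L.~Lov\'asz, \emph{Submodular functions and convexity}, in Mathematical programming: the state of the art, Springer, 1983.

\bibitem[MMR92]{MMR} A.~Messager, S.~Miracle-Sol\'e and J.~Ruiz, \emph{Convexity properties of the surface tension and equilibrium crystals}, J. Statist. Phys. 67 (1992).

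\bibitem[MP22]{MP} A.~Monteil and P.~Pegon, \emph{Mass concentration in rescaled first order integral functionals}, arXiv preprint, March 2022.

\bibitem[Pfi09]{Pfi} C.-E.~Pfister, \emph{Interface free energy or surface tension: definition and basic properties}, arXiv:0911.5232.

\bibitem[Pis96]{Pis} \'A.~Pisztora, \emph{Surface order large deviations for Ising, Potts and percolation models}, Probab. Theory Related Fields 104 (1996).

\bibitem[She05]{She} S.~Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\bibitem[Tim13]{Tim} \'A.~Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. 141 (2013).

\end{thebibliography}
\end{document}
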